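\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\newcommand{\res}{{\upharpoonright}}
\let\phi=\varphi

\begin{document}

\title{Triangle-free subgraphs of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s and Hajnal conjectured that every graph of infinite chromatic number $\kappa$ has a triangle-free subgraph of chromatic number $\kappa$. We refute this in ZFC for every infinite successor cardinal $\kappa$, and we give corresponding examples for odd cycles of every length. We also prove, relative to supercompact cardinals, the consistency of the weak form of the conjecture: for every $\kappa$, all graphs of sufficiently large chromatic number have a triangle-free subgraph of chromatic number~$\kappa$.
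\end{abstract}

\maketitle

\section{Introduction}

Bowler, Carmesin, Komj\'ath, and Reiher~\cite{BCKR} characterised the graphs whose colouring number exceeds an infinite cardinal $\mu$ by means of two kinds of obstruction. Their theorem implies that each such graph has a bipartite subgraph whose colouring number still exceeds~$\mu$.\footnote{Obstructions of type~I are bipartite. The vertices of an obstruction of type~II can be put on two sides, one at a time, so that every vertex with $\mu$ earlier neighbours has $\mu$ of them on the opposite side. The edges between the sides form an obstruction of type~II again.}
So a large colouring number never depends on odd cycles. Whether a large chromatic number can depend on \emph{short} odd cycles is an old problem of Erd\H{o}s and Hajnal.

\begin{dfn}
The \emph{odd girth} of a graph is the length of its shortest odd cycle, or $\infty$ if there is none. A \emph{$\theta$-colouring} of a graph $G$ is a map $V(G)\to\theta$ taking distinct values on adjacent vertices, and the \emph{chromatic number} $\chi(G)$ is the least cardinal $\theta$ for which there is one.
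\end{dfn}

Erd\H{o}s and Hajnal~\cite[Theorem~7.4]{EH} proved that for every infinite $\kappa$ and every positive integer $r$ there is a graph with $\kappa$ vertices, chromatic number $\kappa$, and odd girth greater than $2r+1$. They conjectured that every graph of chromatic number $\kappa$ has a triangle-free subgraph of chromatic number $\kappa$, and they asked the same for subgraphs of any prescribed odd girth (see~\cite{KS}, \cite{Steiner}, and~\cite[Problem~740]{Bloom}). Here and below, subgraphs need not be induced.

For $\kappa=\aleph_0$ the conjecture was proved by R\"odl~\cite{Rodl}, and the version for arbitrary odd girth was recently proved by Steiner~\cite{Steiner}. In 1988, Komj\'ath and Shelah~\cite{KS} used forcing to show that the conjecture consistently fails for $\kappa=\aleph_1$. They left open whether it can be refuted in ZFC. Our main result is that it can, at every infinite successor cardinal, and that excluding infinite cliques is already too much to ask.

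\begin{thm}\label{main}
For every infinite cardinal $\mu$ there is a graph $G$ with $2^\mu$ vertices and $\chi(G)=\mu^+$ such that every subgraph of $G$ without an infinite clique is $\mu$-colourable.
\end{thm}

In particular, there is a graph of chromatic number $\aleph_1$ all of whose triangle-free subgraphs are countably chromatic. The phenomenon is not confined to graphs with triangles. At no value can the odd girth always be increased.

\begin{thm}\label{odd}
For every infinite cardinal $\mu$ and every positive integer $r$ there is a graph $G$ of odd girth $2r+1$ with $\chi(G)=\mu^+$ such that every subgraph of $G$ without a cycle of length $2r+1$ is $\mu$-colourable.
\end{thm}

In these examples the chromatic number is only guaranteed to drop by one cardinal. This leaves the weak form of the conjecture~\cite[Problem~1175]{Bloom}, which asks whether any prescribed chromatic number is attained by a triangle-free subgraph of $G$ as soon as $\chi(G)$ is large enough. We show that this form cannot be refuted, unless large cardinals are inconsistent. Recall that a supercompact cardinal $\kappa$ is \emph{indestructible} if it remains supercompact after any $\kappa$-directed closed forcing~\cite{Laver}.

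\begin{thm}\label{hom}
Let $\kappa$ be either $\aleph_0$ or an indestructible supercompact cardinal, and let $F$ be a graph with fewer than $\kappa$ vertices. Then every graph $G$ with $\chi(G)>\kappa$ has a subgraph $H$ with fewer than $\kappa$ vertices which admits a homomorphism to $F$ and satisfies $\chi(H)=\chi(F)$.
\end{thm}

\begin{cor}\label{weak}
If ZFC is consistent with a proper class of supercompact cardinals, then it is consistent that the following hold for all positive integers $r$.
\begin{enumerate}
\item For every infinite cardinal $\theta$ there is a cardinal $\lambda$ such that every graph $G$ with $\chi(G)\ge\lambda$ has a subgraph of chromatic number $\theta$ and odd girth greater than $2r+1$.
\item For a proper class of cardinals $\lambda$, every graph of chromatic number $\lambda$ has a subgraph of chromatic number $\lambda$ and odd girth greater than $2r+1$.
\end{enumerate}
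\end{cor}

Thus the restriction to successor cardinals in our counterexamples cannot simply be dropped. For graphs of moderate size we can say more, and without large cardinals. In ZFC one can neither widen the gap between $\mu$ and $\mu^+$ nor, for regular $\mu$, avoid large cliques in a counterexample for triangles.

\begin{thm}\label{L}
Assume $V=L$. Let $\mu$ be an infinite cardinal and let $G$ be a graph with fewer than $\aleph_{\mu^+}$ vertices.
\begin{enumerate}
\item If $\chi(G)>\mu^+$, then for every positive integer $r$ some subgraph of $G$ has chromatic number $\mu^+$ and odd girth greater than $2r+1$.
\item If $\mu$ is regular, $\chi(G)>\mu$, and $G$ is $K_n$-free for some finite $n$, then some triangle-free subgraph of $G$ is not $\mu$-colourable.
\end{enumerate}
\end{thm}

The closest relatives of the graph in Theorem~\ref{main} are those which Soukup~\cite{Soukup} built from transitive and coherent ladder systems to settle a question on infinite connectivity, and the simpler example of Bowler and Pitz~\cite{BP}. Our lower bound on the chromatic number is a diagonalisation of the kind used in~\cite{Soukup}. The new point is the colouring of the subgraphs. For Theorem~\ref{odd} we add labels from a generalised Specker graph, a device going back to~\cite{EH} which Lambie-Hanson~\cite{LH} also combined with diagonalisation. Theorem~\ref{L} is related to work of Shelah~\cite{Shelah}, who used $V=L$ to find subgraphs of prescribed chromatic number, with no condition on their cycles.

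Sections~\ref{sec:tri} and~\ref{sec:odd} require no forcing. The set theory used later on can be found in~\cite{Jech} and~\cite{Kunen}.

\section{Triangles}\label{sec:tri}

In this section and the next, $\mu$ is a fixed infinite cardinal. Both of our examples will be presented in the following way.

\begin{dfn}
An \emph{indexed graph} is given by a well-ordered set of vertices and a set of arrows $v\to_i w$ with indices $i<\mu$ such that
\begin{enumerate}
\item[$\bullet$] if $v\to_i w$, then $w$ precedes $v$, and
\item[$\bullet$] for all $v$ and $i$ there is at most one $w$ with $v\to_i w$.
\end{enumerate}
Two vertices are adjacent if there is an arrow between them.
\end{dfn}

Every vertex of an indexed graph has at most $\mu$ earlier neighbours. So its colouring number, and hence its chromatic number, is at most $\mu^+$. A subgraph is again indexed, by those arrows that lie on its edges. We shall colour subgraphs with the help of the next lemma.

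\begin{lem}\label{colour}
Suppose that to each vertex $v$ of an indexed graph $H$ we have assigned a finite sequence $s(v)$ of ordinals below $\mu$. Suppose further that whenever $v\to_j w$ and $s(v)=s(w)$, some entry of $s(v)$ is at least $j$. Then $\chi(H)\le\mu$.
\end{lem}

\begin{proof}
The map $s$ partitions $V(H)$ into at most $\mu$ classes. Within one class the indices of the arrows are bounded below $\mu$, so each vertex has fewer than $\mu$ earlier neighbours in its own class. Hence every class can be coloured greedily with $\mu$ colours. Using disjoint sets of colours for different classes, we get $\chi(H)\le\mu\cdot\mu=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $\alpha<\mu^+$ let $W_\alpha$ be the set of all partial functions from $\mu$ to $\bigcup_{\beta<\alpha}W_\beta$, and put $W=\bigcup_{\alpha<\mu^+}W_\alpha$. Then $|W|=2^\mu$. As $\mu^+$ is regular, every partial function from $\mu$ to $W$ belongs to $W$. Call the least $\alpha$ with $v\in W_\alpha$ the \emph{rank} of $v$, and well-order $W$ so that smaller ranks come first. Every value of a function $v\in W$ then precedes $v$. Let $G$ be the indexed graph on $W$ defined by
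\[
v\to_i w\quad\Longleftrightarrow\quad v(i)=w\ \text{ and }\ v\res i=w\res i\,,
\]
where $v\res i$ is the restriction of $v$ to $\dom(v)\cap i$.

To prove $\chi(G)=\mu^+$, consider any map $c\colon W\to\mu$. We define a partial function $v$ from $\mu$ to $W$ by recursion. Suppose that $v\res i$ is known. If there is some $w\in W$ with $w\res i=v\res i$ and $c(w)=i$, let $v(i)$ be such a vertex. Otherwise leave $v(i)$ undefined. The resulting function $v$ belongs to $W$ and so has a colour $i=c(v)$. Now $v$ itself shows that a suitable vertex existed at step $i$. Therefore $v(i)$ is defined, and it is a neighbour of $v$ of colour $i$. So $c$ is not a $\mu$-colouring.

Next, let $H$ be a subgraph of $G$ without an infinite clique. Call a set $I\subseteq\mu$ \emph{complete for} $v\in V(H)$ if $v\to_i v(i)$ holds in $H$ for every $i\in I$, and $v(i)$ and $v(i')$ are adjacent in $H$ for all distinct $i,i'\in I$. The empty set is complete for $v$, unions of chains of complete sets are complete, and all complete sets are finite. So we may choose a maximal complete set $I(v)$ for each $v$.

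Suppose that $v\to_j w$ in $H$, that $I(v)=I(w)=I$, and that all members of $I$ are smaller than $j$. For $i\in I$ we then have $v(i)=w(i)$, and this vertex is adjacent to $w$ in $H$, because $I$ is complete for $w$. As $w=v(j)$, the set $I\cup\{j\}$ is complete for $v$, contrary to the maximality of $I(v)$. Hence Lemma~\ref{colour} applies to the increasing enumerations of the sets $I(v)$ and yields $\chi(H)\le\mu$.
\end{proof}

\begin{remark}
If $\mu^{<\mu}=\mu$, then even the $K_\mu$-free subgraphs of $G$ are $\mu$-colourable. Indeed, the sets $I(v)$ then have size less than $\mu$. There are only $\mu$ such sets and each is bounded in $\mu$, which is all that the proof of Lemma~\ref{colour} requires.
\end{remark}

\section{Longer odd cycles}\label{sec:odd}

In the previous example, the ends of an arrow of index $j$ reach the same vertex when both follow an arrow of the same smaller index. We now arrange for this to happen after $r$ steps instead of one. Labels on the vertices will keep shorter odd cycles out.

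Fix a positive integer $r$, and put $n=r^2$ and $\Lambda=(2^\mu)^+$.

\begin{dfn}
A \emph{label} is a strictly increasing sequence $a=(a_0,\dots,a_n)$ of ordinals below $\Lambda$. For labels $a$ and $b$ we write $a\prec b$ if
\begin{enumerate}
\item[$\bullet$] $a_{k+r}<b_k$ whenever $0\le k\le n-r$, and
\item[$\bullet$] $b_k<a_{k+r+1}$ whenever $0\le k<n-r$.
\end{enumerate}
Let $S$ be the graph on the labels in which $a$ and $b$ are adjacent if $a\prec b$ or $b\prec a$.
\end{dfn}

Note that $a\prec b$ implies $a_n<b_n$. Moreover, $r$ applications of the first condition show that
\begin{equation}\label{drop}
a^0\prec a^1\prec\dots\prec a^r\quad\text{implies}\quad a^0_n<a^1_{n-r}<\dots<a^r_0\,.
\end{equation}

\begin{lem}\label{girth}
The graph $S$ has no closed walk of odd length at most $2r-1$.
\end{lem}

\begin{proof}
Suppose that there is one. Call a step from $a$ to $b$ \emph{upward} if $a\prec b$ and \emph{downward} otherwise. Reversing the walk if necessary, we may assume that the upward steps are in the majority. So there are $d\le r-1$ downward steps and at least $d+1$ upward steps. Give weight $-r$ to each upward step and weight $r+1$ to each downward step. The total weight is at most $d(r+1)-(d+1)r=d-r<0$.

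Let $a^0,a^1,\dots$ be the labels we meet when going round the walk indefinitely, and let $w_t$ be the weight of the step from $a^t$ to $a^{t+1}$. Put $k_0=0$ and $k_{t+1}=\max(k_t+w_t,0)$. Then $k_t$ is the largest weight of a final segment, possibly empty, of the first $t$ steps. A full round has negative weight, so this maximum is attained by a segment shorter than a round. Hence $k_t\le d(r+1)<n$ for all $t$.

We claim that $a^t_{k_t}<a^{t+1}_{k_{t+1}}$. For a downward step this is the second condition in the definition of $\prec$. For an upward step it follows from the first condition, since $k_t\le k_{t+1}+r\le n$. We have thus found infinitely many distinct ordinals in finitely many labels, which is absurd.
\end{proof}

We now define sets $W_b$ for all labels $b$, by recursion on $b_n$. The members of $W_b$ are the pairs $v=(b,x)$ in which $x$ is a partial function from $\mu$ to $\bigcup_{a\prec b}W_a$. By induction, $|W_b|\le2^\mu$. Let $W$ be the union of all $W_b$, well-ordered so that vertices whose labels have smaller last entries come first.

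For $v=(b,x)$ we write $v(i)$ instead of $x(i)$. For a sequence $s=(s_1,\dots,s_r)$ of ordinals below $\mu$ we put $v(s)=v(s_1)(s_2)\cdots(s_r)$, provided that this is defined. For $i<\mu$ let $Z_i(v)$ be the partial function $s\mapsto v(s)$ on those sequences $s$ of length $r$ all of whose entries are less than $i$. Observe that $Z_i(v)$ is determined by $x\res i$. Let $G$ be the indexed graph on $W$ defined by
\[
v\to_i w\quad\Longleftrightarrow\quad v(i)=w\ \text{ and }\ Z_i(v)=Z_i(w)\,.
\]
Sending each vertex to its label is a homomorphism from $G$ to $S$. So by Lemma~\ref{girth} the odd girth of $G$ is at least $2r+1$.

\begin{lem}\label{large}
We have $\chi(G)=\mu^+$.
\end{lem}

\begin{proof}
Consider any map $c\colon W\to\mu$. For a sufficiently large regular cardinal $\Theta$, take elementary submodels $M_0\in M_1\in\dots\in M_n$ of $H(\Theta)$ of size $2^\mu$, each of which is closed under $\mu$-sequences and contains $G$, $c$, and all ordinals up to and including $2^\mu$. The sets $b_k=M_k\cap\Lambda$ are ordinals, and they form a label $b$.

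We define a vertex $v=(b,x)$ by recursion. Suppose that $x\res i$, and hence $Z_i(v)$, is known. If there is a vertex $w$ whose label $a$ satisfies $a\prec b$ and for which $c(w)=i$ and $Z_i(w)=Z_i(v)$, let $x(i)$ be such a vertex. Otherwise leave $x(i)$ undefined. When the recursion is finished, put $i=c(v)$. It suffices to show that $x(i)$ is defined, for then it is a neighbour of $v$ with the same colour.

Let $Z=Z_i(v)$. By~\eqref{drop}, each value of $Z$ lies in some $W_a$ with $a_n<b_0$. Such a set $W_a$ belongs to $M_0$ and has size at most $2^\mu$, so it is a subset of $M_0$. As $|Z|\le\mu$, we get $Z\in M_0$. Therefore the set
\[
Y=\{a\colon \text{some $w\in W_a$ satisfies $c(w)=i$ and $Z_i(w)=Z$}\}
\]
belongs to $M_0$. We have $b\in Y$, and we need some $a\in Y$ with $a\prec b$.

Call a sequence of length $n+1$ \emph{rich} if it lies in $Y$. Call a shorter sequence $t$ \emph{rich} if $t^\frown\alpha$ is rich for unboundedly many $\alpha<\Lambda$. The set of rich sequences belongs to every $M_k$. By downward induction, all initial segments of $b$ are rich. Indeed, if $t=(b_0,\dots,b_{k-1})$ and $t^\frown b_k$ is rich, then the set of those $\alpha$ for which $t^\frown\alpha$ is rich belongs to $M_k$ and contains $b_k$. If this set were bounded, it would have a bound in $M_k$, that is, below $b_k$.

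In particular, the empty sequence is rich. We extend it one entry at a time, keeping it rich. By elementarity of $M_0$ we can choose $a_0,\dots,a_r$ below $b_0$. Then, for $k=0,\dots,n-r-1$ in turn, elementarity of $M_{k+1}$ allows us to choose $a_{k+r+1}$ strictly between $b_k$ and $b_{k+1}$. The result is a label $a\in Y$ with $a\prec b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Let $H$ be a subgraph of $G$ without a cycle of length $2r+1$. As $G$ has no shorter odd cycles, $H$ has no closed walk of length $2r+1$. For each $v\in V(H)$ choose a sequence $s(v)=(s_1,\dots,s_\ell)$, with $0\le\ell\le r$ as large as possible, such that $H$ contains a path
\[
v\to_{s_1}v_1\to_{s_2}\dots\to_{s_\ell}v_\ell\,.
\]

Suppose that $v\to_j w$ in $H$ and that $s(v)=s(w)=s$. Then $s$ has length $r$, since otherwise $j^\frown s$ would have been a longer choice for $s(v)$. If all entries of $s$ were less than $j$, then $Z_j(v)=Z_j(w)$ would give $v(s)=w(s)$. The two paths from $v$ and $w$ to this vertex, together with the edge $vw$, would form a closed walk of length $2r+1$ in $H$. So some entry of $s$ is at least $j$, and Lemma~\ref{colour} gives $\chi(H)\le\mu$.

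By Lemma~\ref{large} we have $\chi(G)=\mu^+$. In particular $G$ itself does contain a cycle of length $2r+1$, and its odd girth is as claimed.
\end{proof}

\section{Compact $\kappa$}\label{sec:compact}

We turn to the positive results. The subgraphs we look for are of the following form.

\begin{dfn}
Let $F$ and $G$ be graphs and let $p$ be a partial function from $V(G)$ to $V(F)$. Then $G_p$ is the graph on $\dom(p)$ consisting of those edges $vw$ of $G$ for which $p(v)p(w)$ is an edge of $F$.
\end{dfn}

Thus $p$ is a homomorphism from $G_p$ to $F$. So $\chi(G_p)\le\chi(F)$, and the odd girth of $G_p$ is at least that of $F$. The next lemma says how to choose $p(v)$ if we already know how some neighbours of $v$ are going to be coloured.

\begin{lem}\label{choice}
Suppose that $\chi(F)>\theta$. Then to each set $T\subseteq V(F)\times\theta$ we can assign a vertex $a(T)$ of $F$ such that the following holds. If $c$ is a $\theta$-colouring of a graph $G_p$, if $U\subseteq\dom(p)$ is a set of neighbours in $G$ of a vertex $v\in\dom(p)$, and if
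\[
p(v)=a(T)\quad\text{for}\quad T=\{(p(u),c(u))\colon u\in U\}\,,
\]
then $(p(v),c(v))\notin T$.
\end{lem}

\begin{proof}
Let $T$ be given. Suppose that for every $a\in V(F)$ there is some $i(a)<\theta$ such that $(a,i(a))\in T$, while $(b,i(a))\notin T$ for all neighbours $b$ of $a$. Then $a\mapsto i(a)$ is a $\theta$-colouring of $F$, which is impossible. So we can choose $a=a(T)$ such that whenever $(a,i)\in T$, there is a neighbour $b$ of $a$ with $(b,i)\in T$.

In the situation of the lemma, $(p(v),c(v))\in T$ would now give some $u\in U$ such that $p(u)$ is adjacent to $p(v)$ and $c(u)=c(v)$. But then $uv$ would be a monochromatic edge of $G_p$.
\end{proof}

The difficulty in applying this is that a colouring of $G_p$ may depend on all of $p$, so that we do not know the colours in time. If $p$ is generic, however, the colour of each vertex depends on only a small part of it.

\begin{proof}[Proof of Theorem~\ref{hom}]
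The cardinal $\kappa$ is regular and satisfies $\kappa^{<\kappa}=\kappa$. Moreover, the following statement is true, and it remains true after any $\kappa$-directed closed forcing.
\begin{enumerate}
\item[$(*)$] For $\theta<\kappa$, a graph is $\theta$-colourable provided that all its subgraphs with fewer than $\kappa$ vertices are.
\end{enumerate}
For $\kappa=\aleph_0$ this is the theorem of de Bruijn and Erd\H{o}s~\cite{dBE}. For supercompact $\kappa$ it is an instance of the compactness theorem for $\mathcal L_{\kappa,\kappa}$.

It suffices to find, for each cardinal $\theta<\chi(F)$, a partial function $p$ with $|p|<\kappa$ and $\chi(G_p)>\theta$. Indeed, deleting fewer than $\kappa$ vertices preserves $\chi(G)>\kappa$. So we can then choose such graphs disjointly for all $\theta<\chi(F)$ and let $H$ be their union.

Let $P$ be the set of partial functions from $V(G)$ to $V(F)$ of size less than $\kappa$, ordered by extension. Assume for a contradiction that $\theta<\chi(F)$ and that $G_p$ is $\theta$-colourable for every $p\in P$. The forcing $P$ is $\kappa$-directed closed and has the $\kappa^+$-chain condition. It adds a generic function $\phi\colon V(G)\to V(F)$. Every restriction of $\phi$ to fewer than $\kappa$ vertices belongs to $P$. So by $(*)$, applied in the extension, $G_\phi$ has a $\theta$-colouring there. Fix a name $\dot c$ which is forced by the empty condition to be such a colouring. From now on we work in the ground model.

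For each vertex $v$ choose a maximal antichain $A_v$ of conditions deciding $\dot c(v)$, and let $D(v)$ be the union of their domains. Then $|D(v)|\le\kappa$. Call a set of vertices \emph{closed} if it includes $D(v)$ whenever it contains $v$. Each vertex lies in a closed set of size at most $\kappa$, and unions of closed sets are closed. Hence there is a continuous increasing sequence $\langle V_\delta\mid\delta\le\nu\rangle$ of closed sets with $V_0=\varnothing$ and $V_\nu=V(G)$ such that each \emph{block} $B_\delta=V_{\delta+1}\setminus V_\delta$ has size at most $\kappa$.

Let $G'$ be obtained from $G$ by deleting all edges inside blocks. The deleted edges form a $\kappa$-colourable graph, so $\chi(G')>\kappa$. By $(*)$ there is a set $X$ of fewer than $\kappa$ vertices with
\begin{equation}\label{X}
\chi(G'[X])>|V(F)|\cdot\theta\,.
\end{equation}

We construct a continuous $\subseteq$-increasing sequence $\langle p_\delta\mid\delta\le\nu\rangle$ in $P$ and a map $c\colon X\to\theta$ such that
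\begin{enumerate}
\item[$\bullet$] $X\cap V_\delta\subseteq\dom(p_\delta)\subseteq V_\delta$, and
\item[$\bullet$] $p_\delta$ forces $\dot c(u)=c(u)$ for all $u\in X\cap V_\delta$.
\end{enumerate}
We start with $p_0=\varnothing$, and we put $p_{\delta+1}=p_\delta$ if $B_\delta$ misses $X$. So the sequence will change fewer than $\kappa$ times, and the unions taken at limits are conditions. Suppose that $B_\delta$ meets $X$. For $v\in X\cap B_\delta$ let
\[
T_v=\{(p_\delta(u),c(u))\colon u\in N(v)\cap X\cap V_\delta\}\,,
\]
where $N(v)$ denotes the neighbourhood of $v$ in $G$. First extend $p_\delta$ by giving each such $v$ the value $a(T_v)$ from Lemma~\ref{choice}. Then go through these vertices $v$ one by one. Each time, add to the current condition a member of $A_v$ compatible with it, and let $c(v)$ be the value which this member forces. All the domains added lie in the closed set $V_{\delta+1}$, so the resulting condition serves as $p_{\delta+1}$.

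Put $p=p_\nu\res X$. The condition $p_\nu$ forces that $G_p$ is a subgraph of $G_\phi$ and that $\dot c$ extends $c$. So $c$ is a $\theta$-colouring of $G_p$. By Lemma~\ref{choice} we have $(p(v),c(v))\notin T_v$ for all $v\in X$. This says that the map $v\mapsto(p(v),c(v))$ takes distinct values on adjacent vertices of $G'[X]$, contrary to~\eqref{X}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{weak}]
Extending the work of Laver~\cite{Laver}, Apter~\cite{Apter} showed that there is a class forcing extension in which all supercompact cardinals of the ground model are supercompact and indestructible. We may therefore assume that there is a proper class of indestructible supercompact cardinals.

For (1), take such a cardinal $\kappa>\theta$ and put $\lambda=\kappa^+$. By the theorem of Erd\H{o}s and Hajnal quoted in the introduction, there is a graph $F$ with $\theta$ vertices, chromatic number $\theta$, and odd girth greater than $2r+1$. Theorem~\ref{hom} gives the required subgraph, and it has fewer than $\kappa$ vertices.

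For (2), let $\lambda$ be the limit of a strictly increasing sequence $\langle\kappa_i\mid i<\cf(\lambda)\rangle$ of indestructible supercompact cardinals, and let $\chi(G)=\lambda$. We recursively choose disjoint subgraphs $H_i$ of odd girth greater than $2r+1$ with $\chi(H_i)=\kappa_i$ and fewer than $\kappa_{i+1}$ vertices. Before step $i$ at most $|i|\cdot\kappa_i<\lambda$ vertices have been used. So the remaining graph still has chromatic number $\lambda$, and the previous paragraph supplies $H_i$. The union of the $H_i$ is as desired.
\end{proof}

\section{Two limitations}\label{sec:L}

It remains to prove Theorem~\ref{L}. Here condensation takes the place of genericity as a means of knowing colours in time. It does so only at the points of a club, and our first lemma, a standard argument in ZFC, shows that this will be enough.

For a club $C$ in a regular cardinal $\nu$ with $0\in C$, and for $v<\nu$, let $\rho_C(v)$ be the largest member of $C$ not exceeding $v$. The fibres of $\rho_C$ are bounded intervals, which we call the \emph{blocks} of $C$.

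\begin{lem}\label{blocks}
Let $\lambda$ be infinite, and let $G$ be a graph with fewer than $\aleph_{\lambda^+}$ vertices and $\chi(G)>\lambda$. After passing to a subgraph and renaming its vertices, we may assume that $V(G)$ is a regular cardinal $\nu>\lambda$ and that there is a club $C\subseteq\nu$ containing $0$ such that
\begin{enumerate}
\item[$\bullet$] every block of $C$ induces a $\lambda$-colourable graph, and
\item[$\bullet$] for no club $D\subseteq\nu$ does $X_D=\{v<\nu\colon\rho_C(v)\in D\}$ induce a $\lambda$-colourable graph.
\end{enumerate}
\end{lem}

\begin{proof}
Call a set of vertices \emph{small} if it induces a $\lambda$-colourable graph. A union of $\lambda$ small sets is small. Pass to a set of least size $\nu$ which is not small, and identify it with $\nu$. Then bounded sets are small and $\cf(\nu)>\lambda$. As all limit cardinals below $\aleph_{\lambda^+}$ have cofinality at most $\lambda$, the cardinal $\nu$ is regular.

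Suppose that no club $C$ has the second property. Then we can recursively choose clubs $C_0\supseteq C_1\supseteq\cdots$ containing $0$ such that each set $Y_m=\{v\colon\rho_{C_m}(v)\in C_{m+1}\}$ is small. For fixed $v$ the ordinals $\rho_{C_m}(v)$ are non-increasing, so two consecutive ones are equal. Hence the sets $Y_m$ cover $\nu$, which is therefore small. This is a contradiction.
\end{proof}

From now on we assume $V=L$. By the \emph{canonical colouring} of a $\mu$-colourable graph we mean its $<_L$-least $\mu$-colouring.

\begin{lem}\label{cond}
Let $H$ be a $\mu$-colourable graph on a regular cardinal $\nu>\mu$, with canonical colouring $c$. Then there is a club of ordinals $\delta<\nu$ for which $c\res\delta$ is the canonical colouring of $H[\delta]$.
\end{lem}

\begin{proof}
There is a club of ordinals $\delta>\mu$ of the form $M\cap\nu$, where $M$ is an elementary submodel of $L_{\nu^+}$ containing $H$ and $c$. By the condensation lemma, the transitive collapse of such a model is some $L_\beta$. The collapsing map fixes $\mu$ and sends $H$ to $H[\delta]$ and $c$ to $c\res\delta$. So in $L_\beta$ the map $c\res\delta$ is the $<_L$-least $\mu$-colouring of $H[\delta]$. This is also true in $L$, since $<_L$ is absolute and $L_\beta$ is an initial segment of it.
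\end{proof}

\begin{proof}[Proof of Theorem~\ref{L}]
For (1), let $F$ be a graph with $\mu^+$ vertices, chromatic number $\mu^+$, and odd girth greater than $2r+1$. Apply Lemma~\ref{choice} with $\theta=\mu$ and Lemma~\ref{blocks} with $\lambda=\mu^+$. Assume for a contradiction that all graphs $G_p$ are $\mu$-colourable.

We define $\phi\colon\nu\to V(F)$ block by block. Suppose that $\delta\in C$ and that $\phi\res\delta$ is known. Let $c_\delta$ be the canonical colouring of $G_{\phi\res\delta}$. For each $v$ with $\rho_C(v)=\delta$ put
\[
\phi(v)=a\bigl(\{(\phi(u),c_\delta(u))\colon u\in N(v)\cap\delta\}\bigr)\,.
\]
Let $c$ be the canonical colouring of $G_\phi$. By Lemma~\ref{cond} there is a club $D\subseteq C$ such that $c\res\delta=c_\delta$ for all $\delta\in D$. By Lemma~\ref{choice}, the map $v\mapsto(\phi(v),c(v))$ distinguishes any two vertices of $X_D$ which are adjacent in $G$ and lie in different blocks. Combining it with $\mu^+$-colourings of the blocks, we obtain a $\mu^+$-colouring of $G[X_D]$. This contradicts the choice of $C$. So some $G_p$ has chromatic number $\mu^+$.

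We prove (2) by induction on $n$, the case $n\le3$ being trivial. Assume for a contradiction that all triangle-free subgraphs of $G$ are $\mu$-colourable. By the induction hypothesis, so are all its $K_{n-1}$-free subgraphs. Apply Lemma~\ref{blocks} with $\lambda=\mu$.

We define a subgraph $H$ on $\nu$ block by block, in such a way that the earlier neighbours in $H$ of any vertex are independent. Thus $H$ will be triangle-free. Suppose that $\delta\in C$ and that $H[\delta]$ is known, and let $c_\delta$ be its canonical colouring. For each $v$ with $\rho_C(v)=\delta$ we try to choose vertices $w_i(v)$ by recursion on $i<\mu$. If some member of $N(v)\cap\delta$ has colour $i$ under $c_\delta$ and is not adjacent in $G$ to any $w_j(v)$ with $j<i$, let $w_i(v)$ be such a vertex. Otherwise leave $w_i(v)$ undefined. Join $v$ in $H$ to all the vertices so chosen.

Let $c$ be the canonical colouring of $H$, and take a club $D\subseteq C$ with $c\res\delta=c_\delta$ for all $\delta\in D$. Fix $i<\mu$ and put $Y=\{v\in X_D\colon c(v)=i\}$. For $v\in Y$ the vertex $w_i(v)$ is undefined, as it would be a neighbour of $v$ in $H$ of the same colour. So if $uv$ is an edge of $G[Y]$ with $u<\rho_C(v)$, then $u$ is adjacent to $w_j(v)$ for some $j<i$. Choose such a $j$ and put the edge $uv$ into a graph $G^j$ on $Y$.

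Each $G^j$ is $K_{n-1}$-free, because a copy of $K_{n-1}$ with largest vertex $v$ would form a $K_n$ in $G$ together with $w_j(v)$. So each $G^j$ is $\mu$-colourable. As $\mu$ is regular and GCH holds, the union of these graphs has chromatic number at most $\mu^{|i|}\le\mu$. All other edges of $G[Y]$ lie inside blocks, and so $G[Y]$ is $\mu$-colourable. Since this holds for every $i<\mu$, the graph $G[X_D]$ is $\mu$-colourable too, again contrary to the choice of $C$.
\end{proof}

The bound on the number of vertices was used only to make $\nu$ regular. For the colouring number, singular cardinals can be handled by a compactness argument~\cite{BCKR}. No such theorem holds in ZFC for the chromatic number~\cite{Shelah}, and we do not know whether the bound can be removed from Theorem~\ref{L}. Nor do we know whether the weak form of the conjecture, shown here to be consistent, is provable in ZFC.

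\end{document}
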